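\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pt}{\mathrm{pt}}

\title{Dehn surgeries of slope less than eleven and $SU(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all nontrivial knots $K\subset S^3$ and rational slopes $|r|<11$ for which the fundamental group of $r$-surgery on $K$ has no irreducible $SU(2)$-representation. Only the trefoils and cinquefoils occur. In particular, an irreducible representation exists whenever $|r|<5$, as conjectured by Baldwin, Li, Sivek, and Ye. We make no assumption on the numerator of $r$. Degenerate reducible representations are handled by following the Chern--Simons filtration on framed instanton homology through a family of large holonomy perturbations.
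\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Instanton Floer homology is built from representations of 3-manifold groups into $SU(2)$, and it is often used to show that such a group has a representation with non-abelian image. The manifolds for which there is none have a name.

\begin{definition}
A 3-manifold $Y$ is \emph{$SU(2)$-abelian} if no homomorphism $\pi_1(Y)\to SU(2)$ is irreducible, or equivalently if all of them have abelian image.
\end{definition}

Let $K\subset S^3$ be a nontrivial knot. Kronheimer and Mrowka \cite{KM04} showed that $S^3_r(K)$ is not $SU(2)$-abelian for any rational $r\in[0,2]$, and asked about $r=3$ and $r=4$. Baldwin and Sivek \cite{BS23} settled $r=4$, along with the slopes in $(2,3)$ whose numerator is a prime power. Baldwin, Li, Sivek, and Ye \cite{BLSY} settled $r=3$. They conjectured that the same conclusion holds for all rational $r\in[0,5)$ \cite[Conjecture~6.1]{BLSY}.

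Work of Farber, Reinoso, and Wang \cite{FRW} then gave this conjecture for all prime power numerators. More recently, Li and Ye \cite{LY25} proved that if $p/q\in(2,6)$ and $p$ is a prime power or twice a prime power, then only the right-handed trefoil can have an $SU(2)$-abelian $p/q$-surgery. They observed that results of Ghosh and Miller Eismeier \cite{GME}, which depend on forthcoming work, extend this to $p/q\in(2,8]$ for the same numerators.

In all of this work the condition on $p$ serves to make the reducible representations nondegenerate. To our knowledge, no interval larger than $[0,2]$ has been treated in full, and slopes such as $12/5$ and $15/4$ have remained open. Our main theorem removes the condition on $p$ and enlarges the range of slopes.

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a nontrivial knot and let $r\in[0,11)$ be rational. Then $S^3_r(K)$ is $SU(2)$-abelian if and only if either
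\begin{itemize}
\item $K=T_{2,3}$, and $r=6$ or $r=6\pm\frac1k$ for some integer $k\geq1$; or
\item $K=T_{2,5}$, and $r=10$ or $r=10\pm\frac1k$ for some integer $k\geq1$.
\end{itemize}
\end{theorem}

Negative slopes are covered by taking mirrors. In particular, the conjecture above is true:

\begin{corollary}
If $K\subset S^3$ is nontrivial, then $\pi_1(S^3_r(K))$ has an irreducible $SU(2)$-representation for every rational $r$ with $|r|<5$.
\end{corollary}

\begin{remark}
The bound $11$ cannot be increased without adding knots to the list, because $11$-surgery on $T_{3,4}$ is a lens space \cite{Moser}.
\end{remark}

\subsection{Proof outline}
Suppose that $S^3_r(K)$ is $SU(2)$-abelian, with $2<r<11$. The irreducible representations of the knot group then miss a family of parallel lines $L_j$ in the pillowcase. Each line crosses the arc of abelian representations a few times. A crossing is degenerate when it corresponds to a root of the Alexander polynomial $\Delta_K$. We have no control over the Floer homology carried by a degenerate crossing, so we cannot conclude directly that $S^3_r(K)$ is an instanton L-space.

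Instead, we use each line separately. After bending its ends, we realize it by a holonomy perturbation on the fixed manifold $S^3_{12}(K)$. If the framed instanton homology of this manifold is nonzero in odd degree, then that odd part has a Chern--Simons level, and for every $j$ this level is attained at a degenerate crossing of $L_j$. The level changes by a controlled amount between one line and the next. This produces a sequence of integers satisfying certain congruences and inequalities, which we call a \emph{chain}. An elementary argument shows that there are no chains when $r<11$. It follows that $K$ is an instanton L-space knot of genus at most $6$.

The Alexander polynomial of $K$ now lies in a finite list, and this lets us push some $L_j$ off all of its degenerate crossings. Counting intersections with the resulting curve bounds $\Delta_K''(1)$ in terms of the roots of $\Delta_K$ on the unit circle. This bound fails in genus $3$ through $6$, and the instanton L-space knots of genus $1$ and $2$ are known.

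\subsection{Sources of the method}
Realizing curves in the pillowcase by holonomy perturbations is an idea of Floer \cite{BD}. Following a surgery line and bending its ends is the method of Kronheimer and Mrowka \cite{KM04}, developed further by Lin \cite{Lin} and by Sivek and Zentner \cite{SZ}. The link between $SU(2)$-abelian manifolds and instanton L-spaces comes from \cite{BS18}. Our Chern--Simons levels imitate the spectral invariants of symplectic Floer theory \cite{Oh}, and related instanton invariants appear in \cite{Daemi,NST}. We compute Chern--Simons values in the manner of Kirk and Klassen \cite{KK}.

The intersection count rests on work of Herald \cite{Her94,Her97}. Casson-type invariants were applied to cyclic surgeries much earlier, for example in \cite{BN}. We do not use the results of \cite{GME} or \cite{LY25}.

\subsection{Organization}
In \S\ref{sec:pillow} we introduce the lines $L_j$ and define chains. In \S\ref{sec:floer} we show that $K$ is an instanton L-space knot of genus at most $6$, assuming that chains do not exist, and in \S\ref{sec:chains} we prove that they do not. In \S\ref{sec:casson} we establish the bound on $\Delta_K''(1)$, which we apply in \S\ref{sec:proof} to prove Theorem~\ref{thm:main}.

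\section{Lines in the pillowcase}\label{sec:pillow}

Let $E$ be the exterior of $K$, with meridian $\mu$ and Seifert longitude $\lambda$. We take $\Delta_K$ to be symmetric with $\Delta_K(1)=1$, and we regard $SU(2)$ as the unit quaternions. Any $\rho:\pi_1(E)\to SU(2)$ can be conjugated so that
\[ \rho(\mu)=e^{\pi i x},\qquad \rho(\lambda)=e^{2\pi i y},\qquad 0\le x\le1. \]
If $x\in\{0,1\}$ then $\rho$ is central, since $\mu$ normally generates $\pi_1(E)$. In every case $\rho$ determines a point $(x,y)$ of the cut-open pillowcase
\[ C=[0,1]\times\R/\Z. \]
There is one conjugacy class of abelian representations over each point of the arc $y=0$, and there are no others.

Let $X\subset C$ be the image of the irreducible representations, and let
\[ D=\{(s,0)\mid 0<s<1,\ \Delta_K(e^{2\pi is})=0\}. \]
An abelian representation which is a limit of irreducibles lies over $D$; see \cite[Theorem~19]{Klassen}, and \cite[\S3]{KM04} for the central ones. Hence $X\cup D$ is a compact subset of the interior of $C$. Multiplying by the nontrivial character $\pi_1(E)\to\{\pm1\}$ shows that $X$ is invariant under $(x,y)\mapsto(1-x,-y)$.

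Given a rational slope $r>0$, we will always write
\[ \frac r2=\frac PQ \]
with $P,Q$ coprime and positive. The range $2<r<11$ becomes $Q<P<\frac{11}2Q$. For $j\in\Z$, let $L_j\subset C$ be the graph of
\[ \ell_j(x)=\frac{j-Px}{Q}. \]
It depends only on $j$ modulo $Q$, and it meets $y=0$ at the points $(m/P,0)$ with $m\equiv j\pmod Q$.

\begin{lemma}\label{lem:lines}
$S^3_r(K)$ is $SU(2)$-abelian if and only if $X$ is disjoint from every $L_j$.
\end{lemma}

\begin{proof}
Write $r=p/q$ in lowest terms. A representation extends over $S^3_r(K)$ exactly when $px+2qy\in2\Z$. If $p$ is even, then $(P,Q)=(p/2,q)$ and this says that $Px+Qy\in\Z$. If $p$ is odd, then $(P,Q)=(p,2q)$ and it says that $Px+Qy$ is an even integer. In that case the symmetry of $X$ replaces $Px+Qy$ by $P-(Px+Qy)$, and so exchanges even values with odd ones.
\end{proof}

Call an integer $m$ \emph{exceptional} if $0<m<P$ and the order of $e^{2\pi im/P}$ is not a prime power. If $d$ is a power of a prime, then the cyclotomic polynomial $\Phi_d$ takes that prime as its value at $1$, so it cannot divide $\Delta_K$. Therefore
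\begin{equation}\label{eq:exceptional}
(m/P,0)\in D\quad\Longrightarrow\quad m\text{ is exceptional}.
\end{equation}

\begin{definition}\label{def:chain}
A \emph{chain} for $(P,Q)$ is a sequence of exceptional integers $m_j$, indexed by the integers $j\in[\frac P2,\frac P2+Q]$, such that $m_j\equiv j\pmod Q$ for all $j$ and
\[ m_{j+1}^2-m_j^2\in[0,2P]+2PQ\,\Z \]
for all consecutive indices.
\end{definition}

\section{Chern--Simons levels and L-space knots}\label{sec:floer}

Floer homology is taken with complex coefficients. A knot $K$ is an \emph{instanton L-space knot} if $\dim I^\#(S^3_{p/q}(K))=p$ for some $p/q>0$ in lowest terms. This section is devoted to the following result.

\begin{theorem}\label{thm:lspace}
If $K$ is nontrivial and $S^3_r(K)$ is $SU(2)$-abelian for some $r\in(2,11)$, then $K$ is an instanton L-space knot of genus at most $6$.
\end{theorem}

Write $Y=S^3_{12}(K)=E\cup V$. Here $V=S^1\times D^2$, with $S^1\times\pt=\mu$ and $\pt\times\partial D^2=\mu^{12}\lambda$. Let $w$ be the core of $V$. Let $w'=S^1\times\pt\subset S^1\times T^2=T^3$, with product neighborhood $V'$. We form
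\[ M=Y\#T^3 \]
away from $V$ and $V'$, and equip it with the $U(2)$-bundle whose determinant is dual to $w\cup w'$. This bundle is admissible. Let $I(M)$ be its $\Z/8$-graded instanton homology, defined using determinant-one gauge transformations. It consists of two copies of $I^\#(Y,w)$, exchanged by an isomorphism of degree $4$, and $I^\#(Y,w)$ has Euler characteristic $12$ \cite[Corollary~1.4]{Scaduto}. We fix the parity of the grading so that
\begin{equation}\label{eq:euler}
\chi(I(M))=24.
\end{equation}
The group $I(M)$ can be computed from any regular holonomy perturbation of the Chern--Simons functional, small or not, and any two computations are related by continuation isomorphisms; see \cite[Chapter~5]{Donaldson}, \cite{BD}, and \cite[\S3]{KM11}.

We scale $\CS$ so that a gauge transformation of degree one changes it by $\pm1$. Fix a compactly supported 2-form $\omega\geq0$ of integral one on the interior of $D^2$, and a primitive $\eta$ of $\omega$. Let $\theta\in\R/\Z$ be the coordinate on $S^1$. Consider a path of connections $A_t$ which are flat outside $V$, and whose trace-free parts on $V$ are $i(\pi x_t\,d\theta+2\pi h_t\,\eta)$. The first variation $\pm\frac1{4\pi^2}\int\operatorname{tr}(\dot A\wedge F_A)$ of $\CS$ gives
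\begin{equation}\label{eq:variation}
\frac{d}{dt}\CS(A_t)=h_t\,\dot x_t
\end{equation}
up to an overall sign, and we choose the sign of $\CS$ to make this exact. That choice amounts to an orientation of $M$, and does not affect $\dim I(M)$. We orient the disk factor of $V'$ so that the same formula holds there.

A smooth, odd, 2-periodic function $h$ defines a smooth class function on $SU(2)$ by $H(e^{\pi ix})=\int_0^xh$, and hence a perturbation
\[ \Psi_h(A)=\int_{D^2}H\big(\Hol_{S^1\times\{z\}}A\big)\,\omega(z) \]
supported in $V$. We define $\Psi'_h$ in the same way using $V'$. Floer's lemma (\cite[Lemma~5]{BD}, \cite[\S2]{KM04}) identifies the critical points of $\CS-\Psi_h$ with the flat connections outside $V$ whose holonomies around $S^1$ and $\partial D^2$ are simultaneously conjugate to
\begin{equation}\label{eq:floer}
e^{\pi ix}\quad\text{and}\quad-e^{2\pi ih(x)}
\end{equation}
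for some $x$. The minus sign comes from $w$. The same description applies to $\Psi'_h$.

Fix a small $\delta>0$. We write $O(\delta)$ for any quantity bounded by a universal constant times $\delta$. The two flat connections on $T^3$ have Chern--Simons values differing by $\frac12$. This would make the critical values on $M$ periodic with period $\frac12$, whereas our argument needs period $1$. We therefore perturb on $T^3$ as well. Choose a smooth, odd, 2-periodic function $h_0$ which vanishes near $\Z$ and satisfies $|h_0|<\frac12$ and $\int_0^1h_0>\frac12-\delta$.

\begin{lemma}\label{lem:torus}
On $T^3$, the functional $\CS-\Psi'_{h_0}$ has exactly two critical points $t_\pm$. They are irreducible and nondegenerate, and their critical values differ by less than $\delta$ modulo $\Z$.
\end{lemma}

\begin{proof}
The group $\pi_1(T^3\setminus V')$ is generated by a central element $c$ and two elements $a,b$ whose commutator is $\partial D^2$. By \eqref{eq:floer}, a critical point sends $c$ to $e^{\pi ix}$ and $[a,b]$ to $-e^{2\pi ih_0(x)}\neq1$. The images of $a$ and $b$ do not commute, so $c\mapsto\pm1$, and then $[a,b]\mapsto-1$. These are the two usual flat connections $t_\pm$, which are irreducible and have $H^1(T^3;\ad t_\pm)=0$. The perturbation is constant near each of them, so they remain nondegenerate.

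The values of $\CS$ at $t_\pm$ differ by $\frac12$ modulo $\Z$. (One sees this by applying \eqref{eq:variation} to the path $a,b\mapsto1$, $c\mapsto e^{\pi ix}$, on which $h_t=\frac12$. Its ends are joined to $t_\pm$ through connections pulled back from $T^2$ up to a central twist, and $\CS$ is constant along those paths.) The values of $\Psi'_{h_0}$ differ by $\int_0^1h_0$, which is within $\delta$ of $\frac12$.
\end{proof}

Call a smooth function $y:[0,1]\to(-3,4)$ \emph{descending} if
\begin{itemize}
\item $y(0)=\frac72$ and $y(1)=-\frac52$, and $y$ is linear near both endpoints;
\item $y'(x)<0$ whenever $y(x)\in\Z$.
\end{itemize}
Such a function takes integer values at exactly six points, which we call its \emph{crossings}. The function $h(x)=y(x)-\frac72+6x$ extends to a smooth, odd, 2-periodic function, and we define a functional on $M$ by
\[ F_y=\CS-\Psi_h-\Psi'_{h_0}. \]
For a representation of $\pi_1(E)$, condition \eqref{eq:floer} says exactly that its image in $C$ lies on the graph of $y$. The critical set of $F_y$ is obtained by gluing such representations to $t_\pm$. It thus contains two copies of $S^2$ for each crossing, and two copies of $SO(3)$ for each irreducible class lying over the graph.

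\begin{lemma}\label{lem:action}
There is a constant $\kappa$, independent of $y$, such that on the two spheres over a crossing $x$ we have
\[ F_y\equiv\kappa+\int_0^x\big(y(x)-y(u)\big)\,du+O(\delta)\pmod\Z. \]
\end{lemma}

\begin{proof}
Critical values add under connected sum, so by Lemma~\ref{lem:torus} it suffices to work on $Y$. Let $k=y(x)\in\Z$. For $0\le u\le x$, extend the abelian flat connection on $E$ with meridional holonomy $e^{\pi iu}$ over $V$ as
\[ i\left(\pi u\,d\theta+2\pi\left(k-\tfrac72+6u\right)\eta\right). \]
This is a path $A_u$ ending at our critical point. By \eqref{eq:variation},
\[ (\CS-\Psi_h)(A_x)=\CS(A_0)+\int_0^x\left(k-\tfrac72+6u-h(u)\right)du=\CS(A_0)+\int_0^x\big(k-y(u)\big)\,du. \]

It remains to see that $\CS(A_0)$ is independent of $k$ modulo $\Z$. The connection $A_0$ is trivial on $E$, and on $V$ it is pulled back from $D^2$. The clutching functions for two values of $k$ differ by a loop in $SU(2)$, which extends over $D^2$. After a gauge transformation, the two connections therefore agree on $E$ and are both pulled back from $D^2$ on $V$. Along the straight path between them, $\operatorname{tr}(\dot A\wedge F_A)$ is a 3-form pulled back from $D^2$, so it vanishes.
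\end{proof}

\begin{lemma}\label{lem:even}
Let $x$ be a crossing of a descending function $y$, with $(x,0)\notin D$. Then the two critical spheres of $F_y$ over $x$ are Morse--Bott nondegenerate and have even index.
\end{lemma}

\begin{proof}
Let $A$ be the abelian critical point on $Y$. We first show that any 1-form $a$ in the kernel of the Hessian at $A$ is $d_A$-exact. The diagonal and off-diagonal parts of $a$ can be treated separately.

Suppose that $a$ is off-diagonal. The off-diagonal line bundle has holonomy $e^{2\pi ix}\neq1$ around each circle $S^1\times\{z\}\subset V$, so $\nabla_\theta$ is invertible on $V$. After subtracting an exact form, we may assume that $a$ has no $d\theta$ component on $V$. It then leaves the holonomies around these circles unchanged to first order, so the Hessian equation is $d_Aa=0$. Contracting with $\partial_\theta$ gives $\nabla_\theta a=0$, so $a$ vanishes on $V$. Thus $a$ defines a class in the twisted cohomology $H^1(E,\partial E)\cong H^1(E)$. This group is zero because $\Delta_K(e^{2\pi ix})\neq0$, and so $a$ is exact.

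Suppose that $a=ib$ is diagonal. Then $db$ vanishes on $E$, and on $V$ its contraction with $\partial_\theta$ vanishes. So $b$ has the same period $\pi\xi$ around all of the circles $S^1\times\{z\}$, and the Hessian equation on $V$ reads $db=2\pi h'(x)\xi\,\omega$. Applying Stokes' theorem to a disk with boundary $\mu^{12}\lambda$ gives $12\pi\xi=2\pi h'(x)\xi$, that is, $y'(x)\xi=0$. Hence $\xi=0$. Then $b$ is closed, and it is exact because $b_1(Y)=0$.

The perturbations are supported away from the connected sum region and $t_\pm$ are nondegenerate. The Mayer--Vietoris sequence therefore identifies the kernel of the Hessian on $M$, modulo gauge, with the space $\mathfrak{su}(2)/\mathfrak u(1)$ of gluing parameters. This is the tangent space to the critical sphere, which is thus nondegenerate.

To find the parity, change $y$ slightly away from $x$ so that none of its six crossings lies in $D$. This does not alter the Hessian over $x$. Next, add a small holonomy perturbation on $Y$, supported away from the connected sum region, which makes the irreducible critical points on $Y$ nondegenerate. The nondegenerate spheres persist with the same indices. The critical set on $M$ is now Morse--Bott, and consists of twelve spheres and finitely many copies of $SO(3)$. Each sphere contributes $\pm2$ to $\chi(I(M))$, according to the parity of its index, and each $SO(3)$ contributes zero. By \eqref{eq:euler}, all twelve signs are positive.
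\end{proof}

We now bring in the filtration. Let $F$ be a regular holonomy perturbation of $\CS$ on $M$. If we divide only by gauge transformations of degree zero, then $F$ is real-valued, and its Floer complex $C_*(F)$ is $\Z$-graded with finitely many generators in each degree. Its homology is the 8-periodic extension of $I(M)$. We use spectral flow from one reference connection to grade all of these complexes at once.

Fix a degree $n$ in which the homology is nonzero. Let $c(F)$ be the least $a\in\R$ for which some cycle in $C_n(F)$ that is not a boundary is a combination of generators with $F\le a$. In particular, $c(F)$ is the value of $F$ at a generator of degree $n$.

\begin{lemma}\label{lem:lipschitz}
For any two such functionals, $\inf(F'-F)\le c(F')-c(F)\le\sup(F'-F)$.
\end{lemma}

\begin{proof}
Define the continuation map using $F_t=(1-\beta(t))F+\beta(t)F'$, where $\beta$ increases from $0$ to $1$. Along a downward gradient trajectory we have
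\[ \frac d{dt}F_t(A_t)\le\beta'(t)\,(F'-F)(A_t). \]
The continuation map therefore raises the filtration level by at most $\sup(F'-F)$. The auxiliary perturbation needed for transversality adds an error that can be made arbitrarily small. Since this map preserves degrees and is an isomorphism on homology, the upper bound follows. Exchanging $F$ and $F'$ gives the lower bound.
\end{proof}

\begin{proposition}\label{prop:chain}
Suppose that $S^3_r(K)$ is $SU(2)$-abelian with $2<r<11$. If $I(M)$ is nonzero in some odd degree, then there is a chain for $(P,Q)$.
\end{proposition}

\begin{proof}
Use that odd degree to define $c$. Choose $0<\epsilon<\delta$ so that $X\cup D$ lies in the region $\epsilon<x<1-\epsilon$. For each integer $j\in[\frac P2,\frac P2+Q]$ we have
\[ \ell_j(0)\le\frac P{2Q}+1<4\qquad\text{and}\qquad\ell_j(1)\geq-\frac P{2Q}>-3. \]
Hence there is a descending function $y_j$ which equals $\ell_j$ on $[\epsilon,1-\epsilon]$. Its graph misses $X$, by Lemma~\ref{lem:lines}, so the critical set of $F_{y_j}$ consists of twelve spheres.

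Let $F_j$ be a regular perturbation of $F_{y_j}$ with $|F_j-F_{y_j}|<\delta$. We take it so small that each critical point of $F_j$ lies near one of the spheres, with critical value within $\delta$ of the value of $F_{y_j}$ there. We also arrange that each nondegenerate sphere gives rise to just two critical points, the maximum and minimum of a height function. This is possible because holonomy perturbations approximate arbitrary smooth functions on a compact submanifold of irreducible connections \cite[\S3]{KM11}.

By Lemma~\ref{lem:even}, every generator of odd degree lies near a sphere over a point of $D$. In particular, $c(F_j)$ is attained near a sphere over some point $(m_j/P,0)\in D\cap L_j$. Then $m_j\equiv j\pmod Q$, and $m_j$ is exceptional by \eqref{eq:exceptional}. Since $y_j-\ell_j$ is uniformly bounded and supported within $\epsilon$ of the endpoints, Lemma~\ref{lem:action} gives
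\begin{equation}\label{eq:level}
c(F_j)\equiv\kappa-\frac{m_j^2}{2PQ}+O(\delta)\pmod\Z.
\end{equation}

On the other hand, $\int_0^x(y_{j+1}-y_j)=x/Q+O(\delta)$ for all $x\in[0,1]$. The function $F_j-F_{j+1}$ is, up to $O(\delta)$, an average of such integrals. It therefore takes values within $O(\delta)$ of $[0,1/Q]$, and by Lemma~\ref{lem:lipschitz} so does $c(F_j)-c(F_{j+1})$. Comparing with \eqref{eq:level}, we find that the integer $m_{j+1}^2-m_j^2$ lies within $2PQ\cdot O(\delta)$ of $[0,2P]+2PQ\,\Z$. If $\delta$ was chosen small enough, then it lies in this set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lspace}]
Proposition~\ref{prop:nochain} below says that there is no chain for $(P,Q)$. So $I(M)$ is supported in even degrees, by Proposition~\ref{prop:chain}, and \eqref{eq:euler} gives $\dim I^\#(Y,w)=12$.

The surgery exact triangle \cite{Scaduto} relates $I^\#(Y,w)$ and $I^\#(S^3)\cong\C$ to each of $I^\#(S^3_{11}(K))$ and $I^\#(S^3_{13}(K))$. (The choice of bundle is immaterial on these last three manifolds, whose first homology has odd order.) Hence
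\[ \dim I^\#(S^3_{11}(K))\le13\qquad\text{and}\qquad\dim I^\#(S^3_{13}(K))\le13. \]
The second group has Euler characteristic $13$, so $K$ is an instanton L-space knot. For such a knot of genus $g$, Baldwin and Sivek \cite[Theorems~1.1 and~1.18]{BS21} proved that
\[ \dim I^\#(S^3_k(K))=(2g-1)+|k-(2g-1)| \]
for all integers $k>0$. If $g\geq7$, then this is at least $15$ when $k=11$, a contradiction.
\end{proof}

\section{The nonexistence of chains}\label{sec:chains}

Here we supply the arithmetic fact used above. No topology is involved.

\begin{proposition}\label{prop:nochain}
If $P,Q$ are coprime and $Q<P<\frac{11}2Q$, then there is no chain for $(P,Q)$.
\end{proposition}

The idea is that $m_j$ normally increases by $1$ at each step, so that it soon reaches an integer which is not exceptional. It can jump only at a few places, and the jumps do not help.

Suppose for the rest of this section that a chain exists. Then $P$ is not a prime power, and this forces $Q\geq3$.

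\begin{lemma}
We have $Q\neq4$.
\end{lemma}

\begin{proof}
If $Q=4$ then $P$ is $15$ or $21$, and the exceptional integers are those in $(0,P)$ which are prime to $P$.

Let $P=15$. Then $m_8\in\{4,8\}$ and $m_9\in\{1,13\}$. Modulo $120$ we have $m_8^2\in\{16,64\}$ and $m_9^2\in\{1,49\}$, so $m_9^2-m_8^2$ is never in $[0,30]$.

Let $P=21$. Then $m_{11}\in\{11,19\}$, $m_{12}\in\{4,8,16,20\}$, and $m_{13}\in\{1,5,13,17\}$. Modulo $168$, their squares lie in $\{25,121\}$, $\{16,64,88\}$, and $\{1,25,121\}$ respectively. Consecutive differences must lie in $[0,42]$. The first step forces $m_{12}^2\equiv64$, and then the second step is impossible.
\end{proof}

If $Q=3$ then $P\in\{10,14\}$, and if $Q=5$ then $P\le26$. It follows that in all remaining cases
\begin{equation}\label{eq:PQ}
P<6Q-3,\qquad\text{and}\qquad Q\geq5\text{ if $P$ is odd}.
\end{equation}

We center the chain by setting $\tau=j-\frac P2\in[0,Q]$ and $z_\tau=m_j-\frac P2$, and we refer to $\tau$ as \emph{time}. Then $|z_\tau|\le\frac P2-1$, and
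\[ z_\tau=\tau+iQ \]
for an integer $i$, the \emph{track} of the chain at time $\tau$. A step from $z=z_\tau$ to $z'=z_{\tau+1}$ has $z'-z=1+kQ$, where $k$ is the change of track. We call the step a \emph{jump} if $k\neq0$. We have
\[ m_{j+1}^2-m_j^2=z'^2-z^2+P+kPQ, \]
so the condition in Definition~\ref{def:chain} says that
\begin{equation}\label{eq:step}
|z'^2-z^2-nPQ|\le P\quad\text{for some integer }n\equiv k\pmod2.
\end{equation}
The sequence $\tau\mapsto-z_{Q-\tau}$ is therefore also a chain. This \emph{reflection} reverses time and exchanges tracks $i$ and $-1-i$.

\begin{lemma}\label{lem:parity}
If $k$ is even, then $|z'^2-z^2|\le P$. If $k$ is odd, then
\[ P(Q-1)\le|z'^2-z^2|\le P(Q+1)\qquad\text{and}\qquad P\geq4Q+1. \]
\end{lemma}

\begin{proof}
Since $|z'^2-z^2|<P^2/4$, the integer in \eqref{eq:step} satisfies $|n|<\frac1Q+\frac P{4Q}<2$. This gives the bounds on $|z'^2-z^2|$. If $k$ is odd, then $P(Q-1)\le(\frac P2-1)^2$, so $P\geq4Q-\frac4P$. As $P>4$ and $P$ is prime to $Q$, this means that $P\geq4Q+1$.
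\end{proof}

We will mostly restrict to times in $[1,Q-1]$. The first and last of these are $\tau_-$ and $\tau_+=Q-\tau_-$, where $\tau_-=1$ if $P$ is even and $\tau_-=\frac32$ if $P$ is odd. At such times the track lies between $-3$ and $2$.

\begin{lemma}\label{lem:jumps}
Between times $\tau_-$ and $\tau_+$, the only possible changes of track are
\[ 2\leftrightarrow-1,\qquad0\leftrightarrow-3,\qquad1\to2,\qquad-3\to-2. \]
\end{lemma}

\begin{proof}
Consider a jump from time $\tau$, where $1\le\tau\le Q-2$. If $k$ is even, then $|z'-z|\geq2Q-1$, so Lemma~\ref{lem:parity} and \eqref{eq:PQ} give $|z'+z|\le P/(2Q-1)<3$. But $z'+z\equiv2\tau+1\pmod{2Q}$ and $3\le2\tau+1\le2Q-3$, a contradiction.

So $k$ is odd, and Lemma~\ref{lem:parity} gives
\[ \max(z^2,z'^2)\geq(4Q+1)(Q-1)>(2Q-1)^2. \]
On tracks $-2$ through $1$ we have $|z_\tau|\le2Q-1$. The jump therefore starts or ends on track $2$ or $-3$.

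It remains to exclude $k=-1$ and $k=\pm5$. Note that $|z'-z|+|z'+z|\le P-2$. If $k=-1$, then $|z'-z|=Q-1$ and $|z'+z|<P$. If $k=\pm5$, then $|z'-z|<P$ and $|z'+z|\le P-5Q-1<Q-1$. In both cases $|z'^2-z^2|<P(Q-1)$, contrary to Lemma~\ref{lem:parity}.
\end{proof}

When $P$ is odd, we can choose a prime power $d$ dividing $P$ so that $e=P/d$ satisfies
\begin{equation}\label{eq:e}
3\le e<\tfrac{11}{14}Q.
\end{equation}
Indeed, we can take $d\geq7$ unless $P=15$, and in that case $Q\geq7$ and we take $d=5$. No multiple of $e$ is exceptional.

\begin{lemma}\label{lem:end}
At time $\tau_+$ the chain is not on track $2$ or track $-1$.
\end{lemma}

\begin{proof}
On track $2$ we would have $z_{\tau_+}\geq3Q-\frac32>\frac P2$, by \eqref{eq:PQ}. So suppose that the chain is on track $-1$ at time $\tau_+$.

If $P$ is even, then $z=z_{Q-1}=-1$, and the next step leads to $z'=kQ$ with $|k|\le2$. We cannot have $k=0$, because $P/2$ is not exceptional. If $k=\pm2$, then $z'^2-z^2=4Q^2-1>P$, which contradicts Lemma~\ref{lem:parity}. If $k=\pm1$, then that lemma gives both $P\geq4Q+1$ and $Q^2-1\geq P(Q-1)$, and these are incompatible.

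If $P$ is odd, then $\tau_0=Q-\frac e2$ is a time in $[\tau_-,\tau_+]$. The chain is not on track $-1$ at time $\tau_0$, because $(P-e)/2$ is a multiple of $e$. It therefore enters track $-1$ by a jump from some time $\tau\geq\tau_0$, and by Lemma~\ref{lem:jumps} this jump starts on track $2$. Then $z\geq3Q-\frac e2$ and $z'=z+1-3Q$. Using \eqref{eq:e} and $Q\geq5$, we get
\[ z^2-z'^2\geq(3Q-1)(3Q+1-e)>(3Q-1)\left(\tfrac{31}{14}Q+1\right)>\tfrac{11}2Q(Q+1)>P(Q+1). \]
This again contradicts Lemma~\ref{lem:parity}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nochain}]
Consider only the times in $[\tau_-,\tau_+]$. By Lemma~\ref{lem:jumps}, a chain which reaches the pair of tracks $\{2,-1\}$ never leaves it. By Lemma~\ref{lem:end}, it therefore never reaches this pair. By reflection it never visits $\{-3,0\}$ either. So there are no jumps, and after a reflection we may assume that the chain stays on track $1$. Thus every integer $m$ with
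\[ Q+\tau_-\le m-\tfrac P2\le2Q-\tau_- \]
is exceptional.

If $P$ is odd, then these are $Q-2$ consecutive integers. Since $Q\geq5$, \eqref{eq:e} gives $e<Q-1$. So one of them is a multiple of $e$, a contradiction.

If $P$ is even, then they are $Q-1$ consecutive integers. All are less than $P$, so $P\geq4Q$, and hence $P>4Q\geq12$. If $P$ is divisible by a prime power $d\geq7$, then $P/d<Q$. One of our integers is then a multiple of $P/d$, and is not exceptional. Otherwise $P$ divides $60$, so $P\in\{20,30,60\}$. In this case $m=4P/5$ is not exceptional, and yet $m-\frac P2=\frac3{10}P$ lies strictly between $Q$ and $2Q$. Both cases give a contradiction.
\end{proof}

\section{Casson's invariant and roots of the Alexander polynomial}\label{sec:casson}

List the numbers $s\in(0,\frac12)$ with $\Delta_K(e^{2\pi is})=0$ as $s_1,\dots,s_N$, repeated according to multiplicity. For $j\in\Z$ and $s\in(0,\frac12)$, let
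\[ c_j(s)=\#\{m\in\Z\mid m\equiv j\!\!\pmod Q,\ \ s\le m/P\le1-s\}. \]
Say that $j$ is \emph{good} if every point of $L_j\cap D$ corresponds to a simple root of $\Delta_K$. The aim of this section is the following inequality.

\begin{theorem}\label{thm:inequality}
If $S^3_r(K)$ is $SU(2)$-abelian with $r>0$, and $j$ is good, then
\[ |\Delta_K''(1)|\le\sum_{i=1}^Nc_j(s_i). \]
\end{theorem}

We use Herald's work in the following form, where $\sigma_K$ is the Levine--Tristram signature.

\begin{theorem}[\cite{Her94,Her97}]\label{thm:herald}
Let $x_1,\dots,x_n\in(0,1)$ satisfy $(x_i,0)\notin D$. For all sufficiently small neighborhoods $U$ of $X\cup D$ and $U'$ of $D$ in $C$, there is an integral 1-chain $Z$ in $U$, with $\partial Z$ in $U'$, whose algebraic intersection numbers satisfy
\[ \big|Z\cdot\{x=x_i\}\big|=\tfrac12\big|\sigma_K(e^{2\pi ix_i})\big|\qquad\text{and}\qquad\big|Z\cdot\{y=\tfrac12\}\big|=|\Delta_K''(1)|. \]
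\end{theorem}

Here is how this statement is obtained from the references. After a small generic holonomy perturbation in the interior of $E$, the irreducible flat connections form a 1-manifold whose ends limit to abelian connections near $D$. Herald orients this 1-manifold, and $Z$ is its image in $C$. The first equality is \cite[Theorem~0.1]{Her97} for a knot in $S^3$.

For the second, the intersection signs given by Herald's orientation agree, up to an overall sign, with Taubes's spectral flow signs \cite{Taubes} on a homology sphere filling of $E$. The filling $S^3_1(K)$ corresponds to the arc $y=-x/2$. So $Z$ meets this arc algebraically in twice the Casson invariant of $S^3_1(K)$, up to sign, and this is $\pm\Delta_K''(1)$ by Casson's surgery formula. The arc is homotopic to $\{y=\frac12\}$ away from $U'$, with its endpoints staying on $\partial C$.

For example, for $T_{2,3}$ the chain $Z$ is the arc $y=\frac12-3x$ with $\frac16\le x\le\frac56$. It meets $\{x=\frac12\}$ once and $\{y=\frac12\}$ twice, as it should.

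\begin{lemma}\label{lem:push}
Under the hypotheses of Theorem~\ref{thm:inequality}, the line $L_j$ can be modified in an arbitrarily small neighborhood of $L_j\cap D$ to give the graph of a strictly decreasing function which is disjoint from $X\cup D$.
\end{lemma}

\begin{proof}
Let $o\in L_j\cap D$, and let $\chi_0$ be the abelian character over $o$. Since the corresponding root is simple, the irreducible $SU(2)$-characters near $\chi_0$ form a single arc $\{\chi_t\}_{0<t<t_0}$ converging to $\chi_0$. See \cite{FK} and \cite[Theorem~1.2 and Corollary~1.4]{HPS}: near $\chi_0$, the irreducible $SL_2(\C)$-characters lie on one smooth complex curve, whose real points form an arc with $SU(2)$-characters on one side of $\chi_0$ and $SU(1,1)$-characters on the other.

Shrink $t_0$ so that the image of this arc lies in a small disk about $o$, which $L_j$ cuts in half. The image is connected and misses $L_j$, by Lemma~\ref{lem:lines}, so it lies in one of the two open halves. No irreducible character maps to $o$. By compactness of the character variety, there is thus a smaller disk $B$ about $o$ such that $X\cap B$ is contained in the image of the arc. We push $L_j$ slightly into the other half of $B$.
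\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
Let $\gamma$ be the graph given by Lemma~\ref{lem:push}. It crosses $y=0$ in the interior of $C$ at points $x_1,\dots,x_n$, one at or very near each $m/P\in(0,1)$ with $m\equiv j\pmod Q$. Apply Theorem~\ref{thm:herald} with $U$ disjoint from $\gamma$, so that $Z\cdot\gamma=0$.

Orient $\gamma$ from left to right, and orient the circles $\{x=x_i\}$ upward. Their sum is represented by a path across the square $[0,1]\times[0,1]$, which follows $\gamma$ and climbs from $y=0$ to $y=1$ at each $x_i$. This path meets the top and bottom edges of the square only over the points $x_i$, and possibly at corners. It is therefore homotopic to $\{y=\frac12\}$ in the complement of $U'$, with its endpoints staying on $\partial C$. Hence
\[ |\Delta_K''(1)|=\Big|Z\cdot\gamma+\sum_{i=1}^nZ\cdot\{x=x_i\}\Big|\le\frac12\sum_{i=1}^n\big|\sigma_K(e^{2\pi ix_i})\big|. \]
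The function $\sigma_K$ vanishes near $1$ and is invariant under complex conjugation. It jumps only at roots of $\Delta_K$, and there by at most twice the multiplicity. So $\frac12|\sigma_K(e^{2\pi ix_i})|$ is at most the number of indices $k$ with $s_k<x_i<1-s_k$. If $x_i$ is close enough to $m/P$, then each such $k$ satisfies $s_k\le m/P\le1-s_k$. Summing over $i$ completes the proof.
\end{proof}

\section{L-space knots of small genus and Theorem~\ref{thm:main}}\label{sec:proof}

We now combine Theorems~\ref{thm:lspace} and~\ref{thm:inequality} to prove the following.

\begin{theorem}\label{thm:genus}
If $S^3_r(K)$ is $SU(2)$-abelian for some $r\in(2,11)$, then $g(K)\le2$.
\end{theorem}

We first explain why this implies the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $S^3_r(K)$ is $SU(2)$-abelian. Then $r>2$ by \cite{KM04}, so Theorems~\ref{thm:lspace} and~\ref{thm:genus} say that $K$ is an instanton L-space knot of genus $1$ or $2$. In genus $1$, it is $T_{2,3}$ by \cite{BS23}. In genus $2$, it is $T_{2,5}$. Indeed, any other such knot would be hyperbolic and fibered, with nonzero fractional Dehn twist coefficient and fixed-point-free pseudo-Anosov monodromy \cite[\S2]{BLSY}, and no genus-2 knot in $S^3$ has these properties \cite{FRW}.

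The $SU(2)$-abelian slopes of these two knots are known, but we recall the computation. For $K=T_{2,n}$ with $n\in\{3,5\}$, an irreducible representation sends the central element $\mu^{2n}\lambda$ to $-1$. By \cite{Klassen}, the set $X$ is the arc
\[ y=\tfrac12-nx,\qquad\tfrac1{2n}<x<1-\tfrac1{2n}. \]
By Lemma~\ref{lem:lines}, we must decide whether $(P-nQ)x+\frac Q2$ is an integer for some such $x$. If $|P-nQ|\geq2$ then it is, because its values fill an interval of length greater than $1$. If $P=nQ$, then $Q=1$ and it is not; here $r=2n$. If $|P-nQ|=1$, then it takes an integer value exactly when $Q$ is odd. The remaining values $Q=2k$ give $r=2n\pm\frac1k$.
\end{proof}

For the rest of the section, suppose for a contradiction that $S^3_r(K)$ is $SU(2)$-abelian, with $2<r<11$, and that $g=g(K)\geq3$. By Theorem~\ref{thm:lspace}, $K$ is an instanton L-space knot and $g\le6$.

Li and Ye \cite[Theorem~1.9]{LY21} proved that the instanton knot homology of such a knot has dimension at most one in each Alexander grading, and that the nonzero summands alternate in parity. The knot is fibered \cite{BS23}, so the summands in gradings $g$ and $g-1$ are nonzero \cite[Theorem~1.7]{BS22}. As in the proof of \cite[Lemma~2.2]{BLSY}, it follows that the nonzero coefficients of $\Delta_K$ are alternately $1$ and $-1$, beginning with $t^g-t^{g-1}$. Equivalently,
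\[ \Delta_K(t)=1+\sum_{k\in S}\big(t^k-t^{k-1}-t^{1-k}+t^{-k}\big) \]
for some $S\subset\{1,\dots,g\}$ with $g\in S$ and $g-1\notin S$. In these terms,
\begin{equation}\label{eq:S}
\Delta_K(e^{i\theta})=1-4\sin\tfrac\theta2\sum_{k\in S}\sin\big((k-\tfrac12)\theta\big)
\qquad\text{and}\qquad
\Delta_K''(1)=\sum_{k\in S}(4k-2).
\end{equation}

\begin{lemma}\label{lem:good}
Some $j$ is good.
\end{lemma}

\begin{proof}
Let $f$ be the product of those $\Phi_d$ for which $d$ divides $P$ and $\Phi_d^2$ divides $\Delta_K$. We need a residue class modulo $Q$ containing no $m\in(0,P)$ with $f(e^{2\pi im/P})=0$. There certainly is one if $\deg f<Q$.

We have $\deg f\le g\le6$. If $\deg f=6$, then $t^g\Delta_K=f^2$ has even second coefficient, which is false. None of the $d$ is $1$ or a prime power, so $f$ is one of $1$, $\Phi_6$, $\Phi_{10}$, $\Phi_{12}$. We are therefore done unless $f\neq1$ and $Q\le4$. In that case $P$ is even and at least $6$, so $Q=3$. Since $P$ is prime to $3$ and less than $\frac{33}2$, we must have $f=\Phi_{10}$ and $P=10$. The relevant integers $m$ are then $1,3,7,9$, and none is congruent to $2$ modulo $3$.
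\end{proof}

Fix a good $j$, and write $c=c_j$. The points counted by $c(s)$ are spaced $Q/P>\frac2{11}$ apart, so
\begin{equation}\label{eq:c}
c(s)-1<\tfrac{11}2(1-2s),\qquad\text{that is,}\qquad c(s)\le\left\lceil\tfrac{11}2(1-2s)\right\rceil\le6.
\end{equation}

\begin{lemma}\label{lem:trace}
Either $S=\{g\}$, or $S=\{g,1\}$ and $g\le5$.
\end{lemma}

\begin{proof}
Factor $\Delta_K(t)=\prod_{i=1}^g(t+t^{-1}-v_i)$, where $v_i=2\cos(2\pi s_i)$ for $i\le N$. The coefficient of $t^{g-1}$ shows that $\sum v_i=1$. The coefficients of $\Delta_K$ lie in $\{0,\pm1\}$, so its roots satisfy $\frac12<|t|<2$, and hence $|v_i|<\frac52$ for all $i$.

If $i\le N$ and $c(s_i)=l\geq1$, then \eqref{eq:c} gives $2\pi s_i<\pi-\frac{2\pi(l-1)}{11}$. Therefore
\[ c(s_i)-v_i<l+2\cos\frac{2\pi(l-1)}{11}. \]
For $l=1,\dots,6$, the right side is at most
\[ 3,\qquad3.683,\qquad3.831,\qquad3.716,\qquad3.691,\qquad4.082 \]
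respectively. So $c(s_i)<v_i+b$ for all $i\le N$, where $b=4.1$; and we may take $b=\frac{23}6$ instead if no $c(s_i)$ equals $6$. For $i>N$ we have $0<\operatorname{Re}v_i+b$. Summing over all $i$ and applying Theorem~\ref{thm:inequality}, we obtain
\begin{equation}\label{eq:trace}
\Delta_K''(1)<1+bg.
\end{equation}
With $b=4.1$ and $g\le6$, this gives $\Delta_K''(1)<4g+2$. By \eqref{eq:S}, the set $S$ is then $\{g\}$ or $\{g,1\}$.

Suppose that $S=\{6,1\}$, so that $\Delta_K''(1)=24$. Applying $|\sin u|\le|u|$ in \eqref{eq:S} shows that $\Delta_K(e^{i\theta})\geq1-12\theta^2$, which is positive for $|\theta|\le\pi/11$. Thus every $s_i$ exceeds $\frac1{22}$, and $c(s_i)\le5$ by \eqref{eq:c}. Now \eqref{eq:trace} with $b=\frac{23}6$ says that $24<24$, which is absurd.
\end{proof}

\begin{lemma}\label{lem:five-six}
The set $S$ is neither $\{5\}$ nor $\{6\}$.
\end{lemma}

\begin{proof}
Suppose that $S=\{g\}$ with $g\in\{5,6\}$, and set $u=(g-\frac12)\theta$. Then
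\[ \Delta_K(e^{i\theta})=1-4\sin\left(\frac u{2g-1}\right)\sin u. \]
This is positive for $u\in[0,\pi]$, because $u\sin u<\frac94$ there. It is also positive for $u\in[\pi,2\pi]$, where $\sin u\le0$. So every $s_i$ exceeds $\frac2{2g-1}\geq\frac2{11}$, and $c(s_i)\le4$ by \eqref{eq:c}.

The same expression equals $1$ at $u=4\pi$ and $u=5\pi$, and it is negative at $u=\frac92\pi$. If $g=5$, then some $s_i$ therefore lies in $(\frac49,\frac12)$, and has $c(s_i)\le1$. This gives $\sum c(s_i)\le17$, whereas $\Delta_K''(1)=18$. If $g=6$, then two of the $s_i$ lie in $(\frac4{11},\frac5{11})$, and have $c(s_i)\le2$. This gives $\sum c(s_i)\le20$, whereas $\Delta_K''(1)=22$. Both cases contradict Theorem~\ref{thm:inequality}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Lemmas~\ref{lem:trace} and~\ref{lem:five-six} leave five possibilities for $S$. In each of them $\Delta_K$ is a product of distinct cyclotomic polynomials, so every $j$ is good. The last column below is the bound on $\sum c_j(s_i)$ given by \eqref{eq:c}.
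\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c|c}
S&t^g\Delta_K&s_1,\dots,s_N&\Delta_K''(1)&\text{bound}\\\hline
\{3\}&\Phi_6\Phi_{12}&\frac1{12},\frac16,\frac5{12}&10&5+4+1=10\\
\{3,1\}&\Phi_{14}&\frac1{14},\frac3{14},\frac5{14}&12&5+4+2=11\\
\{4\}&\Phi_{10}\Phi_{12}&\frac1{12},\frac1{10},\frac3{10},\frac5{12}&14&5+5+3+1=14\\
\{4,1\}&\Phi_{15}&\frac1{15},\frac2{15},\frac4{15},\frac7{15}&16&5+5+3+1=14\\
\{5,1\}&\Phi_{12}\Phi_{14}&\frac1{14},\frac1{12},\frac3{14},\frac5{14},\frac5{12}&20&5+5+4+2+1=17
\end{array}
\]
Theorem~\ref{thm:inequality} eliminates the second, fourth, and fifth rows.

In the other two rows, it forces $c_j(\frac1{12})=5$ for every $j$. The interval $[\frac P{12},\frac{11P}{12}]$ then contains $5Q$ integers. So $5Q\le\frac56P+1$, which implies that $P\geq6Q-1$. Together with $P<\frac{11}2Q$, this leaves only $(P,Q)=(5,1)$. But the interval $[\frac5{12},\frac{55}{12}]$ contains just four integers, a contradiction.
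\end{proof}

\end{document}
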